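\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}\newtheorem{definition}{Definition}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\D}{\mathbb D}
\newcommand{\CH}{\mathrm{CH}}\newcommand{\SC}{\mathrm{SC}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Int}{\mathrm{Int}}\newcommand{\vol}{\mathrm{vol}}\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\red}{\mathrm{red}}\newcommand{\an}{\mathrm{an}}
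\newcommand{\tM}{\widetilde M_K}\newcommand{\kk}{\mathsf k}\newcommand{\gr}{\mathsf g}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}\newcommand{\fU}{\mathfrak U}\newcommand{\fV}{\mathfrak V}

\begin{document}
\title{A Gross--Zagier Formula on Siegel 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Kudla's arithmetic inner product formula for Shimura curves on Siegel 3-folds, for tempered cusp forms of weight $5/2$ that satisfy a local period condition. It follows that a simple central zero of the $L$-function of a semistable symplectic cusp form on $\GL_4$ of trivial weight produces a homologically trivial cycle of infinite order. The key fact is that the reduction of these curves at a bad prime is governed by definite theta series.
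\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

Let $X$ be a smooth projective 3-fold over $\Q$, and let $\CH^2_0(X)$ be its Chow group of homologically trivial 1-cycles. Beilinson \cite{Be} and Bloch \cite{Bl} conjecture that the rank of this group is the order of vanishing of $L(s,H^3(X))$ at the center. In particular, a simple zero should produce a cycle of infinite order. For modular curves, the analogous implication comes from the Gross--Zagier formula \cite{GZ}.

For Siegel 3-folds, Qiu \cite{Qiu} proved that all Tate classes come from special cycles and from the boundary, and asked in \cite[Rem.~2]{Qiu} for a description of the homologically trivial special 1-cycles. Kudla's program predicts the answer. A cusp form of genus 2 and weight $5/2$ determines a combination of Shimura curves, whose height should be the central derivative of its $L$-function \cite[\S8]{Ku}. Kudla and Rapoport \cite{KR} began the study of this case.

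Such formulas are known for Shimura curves \cite{KRY} and, under local hypotheses, for unitary groups \cite{LL}. For orthogonal groups, the local terms are known at infinity \cite{BY,GaS} and at odd primes of good reduction \cite{LZ}. Two obstacles to a global formula are pointed out in \cite{LZ}, and again in the recent paper \cite{Li}: the prime 2, and the lack of the split places used in \cite{LL}. This paper overcomes both for Siegel 3-folds.

Let $B$ be an indefinite quaternion algebra over $\Q$. It determines a quadratic space $V$ of signature $(3,2)$, the group $G=\mathrm{GSpin}(V)$, and Shimura 3-folds $M_K$. For $B=M_2(\Q)$ we have $G=\GSp_4$, and these are the usual Siegel 3-folds. Put $\CH^2(M)=\varinjlim\CH^2(M_K)\otimes\C$. It injects into the same group over $\bar\Q$. Let $\CH^2_0(M)$ be the homologically trivial part and $\SC^2(M)$ the span of the Shimura curves. Our main result is the following.

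\begin{theorem}\label{main}
Let $\Pi$ be a cuspidal automorphic representation of $\GL_4(\A)$, of symplectic type and cohomological with trivial coefficients. Suppose that $L(s,\Pi)$ has a simple zero at $s=\frac12$.
\begin{itemize}
\item[(1)] Assume that $\epsilon(\frac12,\Pi\otimes\chi)=-1$ for some quadratic character $\chi$ with $\chi_p\ne1$ at every prime where $\Pi$ ramifies. Then, for some $B$, the space $\SC^2(M)\cap\CH^2_0(M)$ contains an irreducible $G(\A_f)$-module $\otimes\pi_p$ such that $\pi_p$ has the $L$-parameter of $\Pi_p$ for every $p$.
\item[(2)] The assumption in (1) holds if $\Pi$ is semistable, that is, if every $\Pi_p$ has Iwahori fixed vectors. One may then take $B$ ramified exactly where $\epsilon(\frac12,\Pi_p)=-1$.
\end{itemize}
Moreover, with no hypothesis:
\begin{itemize}
\item[(3)] For $B=M_2(\Q)$, the space $\SC^2(M)\cap\CH^2_0(M)$ contains infinitely many non-isomorphic irreducible $\GSp_4(\A_f)$-modules.
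\end{itemize}
\end{theorem}

\begin{remark}
Part (2) covers the symmetric cube of any semistable elliptic curve over $\Q$, and the spin $L$-function of any paramodular newform of general type, weight 3 and squarefree level. Sweeting \cite{Sw} has proved a rank one theorem for Selmer groups in this setting, which takes the nontriviality of an Abel--Jacobi class as input. We prove nontriviality in the Chow group only.
\end{remark}

Theorem \ref{main} is deduced from Kudla's formula, whose proof takes up most of the paper. The arithmetic theta lift $\Theta(f,\varphi)$ and the normalized zeta integrals $Z_p^\natural$ are defined in Section \ref{not}, and the height in Section \ref{ht}.

\begin{theorem}\label{gz}
Let $\sigma$ be a cuspidal automorphic representation of $\Mp_4(\A)$ generated by a holomorphic form of weight $5/2$. Suppose that, for every prime $p$, $\sigma_p$ is tempered, has a nonzero theta lift $\pi_p$ to $\SO(V_p)$, and
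\begin{itemize}
\item[(A)] $\pi_p$ has a nonzero vector fixed by $\SO(U)$ for some anisotropic 3-dimensional $U\subset V_p$.
\end{itemize}
Then $L(\frac12,\sigma)=0$. The classes $\Theta(f,\varphi)$ lie in $\SC^2(M)\cap\CH^2_0(M)$, and their Beilinson--Bloch heights are unconditionally defined. For factorizable holomorphic $f_i\in\sigma$ and factorizable $\varphi_i\in\cS(V(\A_f)^2)$,
\[
\langle\Theta(f_1,\varphi_1),\Theta(f_2,\varphi_2)\rangle
=\kappa\,\frac{L'(\frac12,\sigma)}{\zeta(2)\zeta(4)}\prod_pZ_p^\natural(f_1,f_2,\varphi_1,\varphi_2),
\]
where $\kappa\ne0$ depends only on $B$ and the Haar measures.
\end{theorem}

\begin{remark}
Condition (A) holds for unramified $\pi_p$, and for some member of every tempered Vogan packet (Lemma \ref{ggp}). We have not removed it in general. When $L'(\frac12,\sigma)=0$ we show that the heights vanish, but not that the cycles do. The deduction of Theorem \ref{main} uses Arthur's classification, through \cite{GI,Is,Wa}.
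\end{remark}

The proof of Theorem \ref{gz} has three steps.
\begin{itemize}
\item[Step 1.] One pair of test vectors suffices. At each bad prime, including 2, we choose them supported on pairs $(x,y)$ with nonsingular Gram matrix and with $x^\perp$, $y^\perp$ anisotropic. The curves are then complete and have supersingular reduction at the bad primes.
\item[Step 2.] At a bad prime, we extend all these curves to one regular model, in such a way that their intersection numbers with any vertical cycle form a theta series of a definite space. Theta dichotomy makes this series orthogonal to $\sigma$. So no vertical correction is needed, and the local height is zero.
\item[Step 3.] At the other places we apply the arithmetic Siegel--Weil formula. The Kudla--Millson forms of our curves are rapidly decreasing, which disposes of the boundary. The doubling method then gives the $L$-derivative.
\end{itemize}

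Step 2 is the main new point. It works at any level and needs no description of the special fiber. The idea of removing bad terms by nearby theta series is due to Yuan, Zhang and Zhang \cite{YZZ} for Shimura curves. Test functions of nonsingular support, and the treatment of the archimedean error term, follow Li and Liu \cite{LL}.

\section{Notations}\label{not}

We use the standard additive character of $\A/\Q$, and write $\epsilon(\cdot)$ for root numbers. For $\tau=u+iv$ in a Siegel half space, put $q^T=e^{2\pi i\,\tr T\tau}$. Hermitian forms are linear in the first variable.

\subsection{Siegel 3-folds}
Put $V=\Q\oplus B$ and $Q(a,b)=a^2+\mathrm{Nrd}(b)$. At each place $v$, the split and the division algebra give two such spaces $V_v^+$ and $V_v^-$ of discriminant 1. We set $\epsilon(V_v^\pm)=\pm1$. The space $V_\infty^-$ is positive definite.

Let $H=B^2$, a right $B$-module. The map $(a,b)\mapsto\left(\begin{smallmatrix}a&b\\ \bar b&-a\end{smallmatrix}\right)$ embeds $V$ in $\End_B(H)$ with $x^2=Q(x)$. It identifies $G$ with the group of unitary similitudes of $H$. For neat $K$, the variety $M_K$ classifies polarized abelian 4-folds $A$ up to isogeny, with $B$-action and level structure $\eta$. We write $\tM$ for a smooth projective toroidal compactification.

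A quasi-endomorphism of $A$ or of $A[p^\infty]$ is \emph{special} if it is $B$-linear, Rosati symmetric and of trace zero. The level structure carries special quasi-endomorphisms of $A$ into $V(\A_f)$.

\subsection{Special cycles}
For $x\in V^n$ let $Q(x)$ be its Gram matrix, with diagonal entries $Q(x_i)$. Let $T>0$ have size 2, and let $\Omega\subset V(\A_f)^2$ be compact, open and $K$-stable. The pairs $(A,x)$ with $x$ special, $Q(x)=T$ and $\eta(x)\in\Omega$ form a smooth curve $Z(T,1_\Omega)$, finite and unramified over $M_K$.

Extend by linearity, and add Kudla's terms for singular $T$. By \cite{Zh,BR}, the series $\sum_TZ(T,\varphi)q^T$ is a modular form of weight $5/2$ with values in $\CH^2(M)$. It is equivariant for the Weil representation $\omega$ of $\Mp_4(\A_f)\times G(\A_f)$. Its Petersson product with a cusp form $f$ is $\Theta(f,\varphi)$.

\subsection{Theta correspondence}\label{theta}
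An irreducible genuine representation $\sigma_v$ of $\Mp_4(\Q_v)$ lifts to exactly one 5-dimensional space of discriminant 1 \cite{AB,GSa}. In Theorem \ref{gz}, $\sigma_\infty$ is a holomorphic discrete series, and it corresponds to the trivial representation of $\SO(V^-_\infty)$. Hence:
\begin{itemize}
\item[(O)] $\sigma$ is orthogonal to all theta functions of $V$, and to those of any 5-dimensional rational space of discriminant 1 that differs from $V$ at some prime.
\end{itemize}

For tempered $\sigma_p$, the full theta lift $\pi_p$ is irreducible and tempered, and the full lift of $\pi_p$ is $\sigma_p$. This is \cite[Thm.~8.1]{GSa} together with Howe duality. Put $L(s,\sigma)=\prod_pL(s,\pi_p)$ and
\[
Z_p(f_1,f_2,\varphi_1,\varphi_2)=\int_{\Sp_4(\Q_p)}\langle\omega(g)\varphi_{1,p},\varphi_{2,p}\rangle\,\overline{\langle\sigma_p(g)f_{1,p},f_{2,p}\rangle}\,dg .
\]
Set $Z_p^\natural=Z_p\,\zeta_p(2)\zeta_p(4)/L(\frac12,\pi_p)$. This is 1 for unramified data.

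\subsection{Green forms}\label{green}
Let $\D$ be the space of oriented negative planes in $V_\R$. For $x\in V_\R^n$ and $z\in\D$, let $x_z$ be the projection of $x$ to $z$. Put $R=-\tr Q(x_z)$ and $|x|_z^2=\tr Q(x)+2R$. For nonsingular $Q(x)$, we have the Kudla--Millson form $\kk(x)$ \cite{KM} and the Garcia--Sankaran form $\gr(x)$. They have the following properties \cite[\S2]{GaS}.
\begin{itemize}
\item[(i)] $\gr(x)$ is locally integrable and smooth off $\D_x=\{R=0\}$, and $dd^c\gr(x)+\delta_{\D_x}=\kk(x)$.
\item[(ii)] $\kk(x)$ and its derivatives are bounded by a polynomial in $|x|_z$ times $e^{-4\pi R}$. The same holds for $\gr(x)$ where $R\ge1$.
\item[(iii)] If $x,y\in V_\R^2$ and $Q(x,y)$ is nonsingular, then
$\int_{\D_x}\gr(y)+\int_\D\gr(x)\wedge\kk(y)=\int_\D\gr(x,y)$.
\end{itemize}
Here (iii) is the star product formula integrated over $\D$. Its exact terms satisfy the bound in (ii), so they contribute nothing.

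\subsection{The arithmetic Siegel--Weil formula}
Let $I(s)$ be the Siegel degenerate principal series of $\Mp_8$, normalized to be unitary at $s=0$. A function $\varphi\in\cS(V_p^4)$ gives $\Phi_\varphi(g)=\omega(g)\varphi(0)\in I_p(0)$.

Take $\varphi=1_\Omega$ with $\Omega=\prod\Omega_p\subset V(\A_f)^4$ stable under $K$, and take the section of weight $5/2$ at infinity. We obtain an Eisenstein series $E(\tau,s)$ of genus 4. Its nonsingular Fourier coefficients are products $\prod_vW_{T,v}(s)$, and at least one factor vanishes at $s=0$.

Call $p$ \emph{good} if it is odd, $K_p$ is the hyperspecial group of a self-dual lattice $\Lambda_p$, and $\Omega_p=\Lambda_p^4$. Then $M_K$ has a smooth model at $p$. The locus where a special endomorphism deforms is \'etale locally a Cartier divisor on it.

For nonsingular $T$ of size 4, consider the moduli space of $(A,x)$ over this model with $Q(x)=T$ and $\eta(x)\in\Omega$. Let $\Int_p(T)$ be $\log p$ times the Euler characteristic, on this space, of the derived intersection of the four divisors. Also put
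\[
\Int_\infty(T,v)=\frac12\int_{M_K(\C)}\ \sum_{x\in V^4,\ Q(x)=T}1_\Omega(h^{-1}x)\,\gr(xv^{1/2}),
\]
where $h\in G(\A_f)$ is the adelic coordinate on $M_K(\C)$.

\begin{theorem}[\cite{BY,GaS,LZ}]\label{asw}
There is a constant $\kappa_0\ne0$ such that, for nonsingular $T$ and for $w$ equal to $\infty$ or a good prime,
\[
\vol(K)\,\Int_w(T)\,q^T=\kappa_0\,W'_{T,w}(0)\prod_{v\ne w}W_{T,v}(0).
\]
\end{theorem}

The constant at a good prime is independent of $T$ by \cite{LZ}. It agrees with the constant at infinity by \cite[Thm.~1.2, Rem.~1.3]{BY}.

\section{Heights and Proof of Theorem \ref{main}}\label{ht}

\subsection{The height pairing}
We recall the pairing of \cite{Be,Bl,GS2}, with regular alterations \cite{dJ} in place of regular models. Let $Z$ be a homologically trivial complex combination of curves on $\tM$, and let $|Z|$ be the union of these curves. For a prime $p$ put $W=W(\bar{\mathbb F}_p)$ and $L=W[1/p]$.

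Let $\cY$ be regular, flat and projective over $W$, with an alteration $\rho:\cY_L\to(\tM)_L$ of degree $d$. Write $F^i$ for the codimension filtration on $K_0\otimes\C$ with supports. It is multiplicative \cite{GS1}. An \emph{extension} of $Z$ is a class $\xi\in F^2$ on $\cY$ whose generic fiber is supported on $\rho^{-1}|Z|$ and equals $\rho^*[\cO_Z]$ modulo $F^3$. It is \emph{flat} if $\chi(\xi\cdot\cF)=0$ for every coherent sheaf $\cF$ on the special fiber with support of dimension at most 2.

Suppose that $Z$ has a flat extension $\xi$ at each $p$, on a smooth model for almost all $p$. Choose a current $g$, smooth off $|Z|$, with $dd^cg+\delta_Z=0$. For a cycle $Z'$ disjoint from $|Z|$, with any extensions $\xi'$, put
\[
\langle Z',Z\rangle_p=d^{-1}\chi(\xi'\cdot\bar\xi)\log p,\qquad
\langle Z',Z\rangle_\infty=\frac12\int_{Z'}\bar g,\qquad
h_Z(Z')=\sum_v\langle Z',Z\rangle_v .
\]
By the projection formula, a further alteration changes nothing. By the product formula, $h_Z$ is a linear form on $\CH^2(\tM)\otimes\C$. If $Z'$ is also homologically trivial and has flat extensions, then $h_Z(Z')$ is independent of the choices and is Hermitian.

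\begin{definition}
A combination $Z$ of complete curves in $M_K$ is \emph{admissible} if
\begin{itemize}
\item[(a)] $\int_Z\alpha=0$ for every smooth $(1,1)$-form $\alpha$ of moderate growth on $M_K(\C)$ with $dd^c\alpha=0$;
\item[(b)] at each $p$ it has a flat extension whose support misses the closure of the preimage of the boundary.
\end{itemize}
\end{definition}

Smooth forms on $\tM$ have moderate growth, so (a) makes $Z$ homologically trivial on $\tM$.

\begin{lemma}\label{adm}
The classes of admissible cycles form a $G(\A_f)$-stable subspace of $\CH^2_0(M)$. The formula $\langle Z',Z\rangle=\vol(K)h_Z(Z')$ defines an invariant Hermitian form on it.
\end{lemma}

\begin{proof}
Let $Z,Z'$ be admissible, with $Z'$ zero in $\CH^2(M_K)\otimes\C$. We show that $h_Z(Z')=0$. On $\tM$, the cycle $Z'$ is rationally equivalent to a homologically trivial cycle $Z''$ in the boundary. By (b), $\langle Z'',Z\rangle_p=0$ for all $p$.

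By symmetry, $\langle Z'',Z\rangle_\infty$ is computed by integrating over $Z$ a Green form $g''$ of $Z''$ with zero curvature and logarithmic singularities. Its restriction to $M_K$ defines a class in $H^3_{\mathcal D}(M_K,\R(2))\otimes\C$. By \cite{Bu}, up to $\partial$- and $\bar\partial$-exact forms this restriction is a $dd^c$-closed form with logarithmic singularities along the boundary of $\tM$. Such a form has moderate growth, so the integral vanishes by (a).

Changes of level and Hecke translations extend to generically finite maps of suitable toroidal compactifications. Pull-back by such a map preserves (a) and (b), by the projection formula, and multiplies $h$ by the degree. The lemma follows.
\end{proof}

\subsection{Condition (A)}

\begin{lemma}\label{ggp}
Let $\phi$ be a tempered symplectic parameter of dimension 4 over $\Q_p$, and let $\chi\ne1$ be a quadratic character. Let $\pi$ be the member of the Vogan packet whose character takes the value
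\[
\epsilon(\phi_i)\,\epsilon(\phi_i\otimes\chi)\,\chi(-1)^{\dim\phi_i/2}
\]
on each irreducible symplectic summand $\phi_i$. Then $\pi$ satisfies \emph{(A)}. It lives on the space with $\epsilon(V_p)=\epsilon(\phi)\epsilon(\phi\otimes\chi)$.
\end{lemma}

\begin{proof}
Each $V_p^\pm$ contains a 4-dimensional subspace $U_4=\mathbb H\oplus P$ with discriminant character $\chi$. Here $\mathbb H$ is a hyperbolic plane and $P$ is anisotropic. Let $\tau$ be the representation of $\SO(U_4)$ induced from the character $\mu\otimes1$ of $\GL_1\times\SO(P)$, for a general unitary $\mu$.

These two representations form the Vogan packet of $\mu\oplus\mu^{-1}\oplus1\oplus\chi$. By the local Gross--Prasad conjecture, proved in \cite{Wa}, $\tau^\vee$ is a quotient of the restriction of the stated $\pi$.

Choose $w\in\mathbb H$ with $Q(w)\ne0$ not represented by $P$. Then $U=w^\perp\cap U_4$ is anisotropic, and $\SO(U)$ is transitive on the isotropic lines of $U_4$. An isotropic vector $e\neq0$ has $(e,w)\ne0$. So an element of $\SO(U)$ preserving its line fixes $e$, and the inducing character is trivial on it. Thus $\tau^\vee$ has an $\SO(U)$-fixed vector. So does $\pi$, because $\SO(U)$ is compact.
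\end{proof}

We now deduce Theorem \ref{main} from Theorem \ref{gz}. We need the multiplicity formula of Gan and Ichino \cite{GI}, whose hypothesis on inner forms is supplied by \cite{Is}. Let $\Pi=\boxplus\Pi_i$ be a sum of distinct cuspidal symplectic representations. Let $\sigma_v$ be the theta lifts of members of the local Vogan packets, with characters $\eta_v$. Then $\otimes\sigma_v$ is in the discrete spectrum if and only if $\prod_v\eta_v(\Pi_{i,v})=\epsilon(\Pi_i)$ for each $i$. In our case it is then cuspidal, since $\sigma_\infty$ is tempered.

\begin{proof}[Proof of Theorem \ref{main}]
(1) Each $\Pi_p$ is tempered \cite{Ca}. Choose $\pi_p$ by Lemma \ref{ggp}, using $\chi_p$ at the ramified primes. At the other primes the packet has one member, and $\epsilon(\Pi_p\otimes\chi')=1$ for all quadratic $\chi'$. Since $\Pi_\infty\otimes\chi_\infty\cong\Pi_\infty$, we get
\[
\prod_p\epsilon(V_p)=\epsilon(\Pi)\epsilon(\Pi\otimes\chi)=1 .
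\]
So the $V_p$ come from an indefinite $B$.

At infinity take the trivial representation of $\SO(V_\infty^-)$. The product of all the signs is now $-1=\epsilon(\Pi)$, so $\sigma$ is automorphic. The forms $Z_p$ are nonzero by Lemma \ref{reg} below. By Theorem \ref{gz}, $\Theta$ is nonzero on $\sigma$. By Section \ref{theta}, its image is $\otimes\pi_p$.

(2) Take $\chi$ ramified at every prime where $\Pi$ ramifies. Then $\epsilon(\Pi_p\otimes\chi_p)=\chi_p(-1)^2=1$ for all $p$, while $\epsilon(\Pi_\infty)=i^4i^2=-1$.

(3) For every large prime $p$ there are newforms $\Pi_1,\Pi_2$ on $\Gamma_0(p)$, of weights 4 and 2, with $L(\frac12,\Pi_1)\ne0$ \cite{IS} and with a simple central zero for $\Pi_2$ \cite{KoM}. Both have local root number $+1$ at $p$. So both $\Pi_{i,p}$ are the twist of the Steinberg representation by the nontrivial unramified quadratic character.

The packet of $\Pi_1\boxplus\Pi_2$ at $p$ has two members, both on $V_p^+$. Lemma \ref{ggp} gives one of them for unramified $\chi$ and the other for ramified $\chi$. So both satisfy (A).

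The product of the two conditions in the multiplicity formula holds, as in (1). Exchanging the two members changes the sign in each condition. Hence one choice is automorphic. Theorem \ref{gz} applies to it with $B=M_2(\Q)$, and distinct $p$ give distinct modules.
\end{proof}

\section{The choice of test vectors}

From now on $\sigma$ is as in Theorem \ref{gz}. Fix a prime $p$ and $0\ne f\in\sigma_p$. Let $\iota$ be the doubling map from $\Mp_4\times\Mp_4$ to $\Mp_8$, and let $\delta$ represent its open orbit on the Lagrangian Grassmannian. For $\Phi\in I_p(0)$ put
\[
Z(\Phi)=\int_{\Sp_4(\Q_p)}\Phi(\delta\iota(g,1))\,\overline{\langle\sigma_p(g)f,f\rangle}\,dg .
\]
Then $Z(\Phi_{\varphi_1\otimes\bar\varphi_2})=Z_p(f,f,\varphi_1,\varphi_2)$.

\begin{lemma}\label{reg}
There is $\varphi\in\cS(V_p^4)$, supported where $\det Q\ne0$, with $Z(\Phi_\varphi)\ne0$.
\end{lemma}

\begin{proof}
Write $\|\Phi\|_r$ for the $L^r$-norm of $g\mapsto\Phi(\delta\iota(g,1))$. Every $\Phi\in I_p(0)$ is bounded by a multiple of the positive spherical function $\Phi^\circ$ of exponent $5/2$. On the Cartan double coset with $|a_1|\le|a_2|\le1$, this function has size $|a_1a_2|^{5/2}$, and the coset has volume of size $|a_1|^{-4}|a_2|^{-2}$. So $\|\Phi^\circ\|_r<\infty$ for $r>8/5$. Tempered coefficients lie in $L^{2+\varepsilon}$. Hence $Z$ converges, and it is continuous for each norm $\|\cdot\|_r$ with $8/5<r<2$.

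The form $Z$ is nonzero on the sections supported on the open orbit. The space $I_p(0)$ is the sum of the images of $\cS((V_p^\pm)^4)$ (see \cite{GSa}). By dichotomy, $Z$ kills the summand that does not come from $V_p$. So $Z(\Phi_\varphi)\ne0$ for some $\varphi\in\cS(V_p^4)$.

Let $\varphi_m$ be the restriction of $\varphi$ to $\{|\det Q|\le p^{-m}\}$. It suffices to prove that $Z(\Phi_{\varphi_m})\to0$.

Let $O(T)\,dT$ be the push-forward of $\varphi(x)\,dx$ under $Q$. Up to a constant, its Fourier transform is the restriction $b\mapsto\Phi_\varphi(wn(b))$ to the big cell. This function is in $L^r(\Sym_4(\Q_p))$ for $5r/2>4$. By Hausdorff--Young, $O\in L^{r'}$ for some $r'>2$.

The unitary norm of $I_p(0)$ can be computed on the open orbit or on the big cell. So
\[
\|\Phi_{\varphi_m}\|_2^2\ll\int_{|\det T|\le p^{-m}}|O(T)|^2\,dT\ll p^{-cm}
\]
for some $c>0$. The last step uses H\"older's inequality and the compact support of $O$.

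Next, $\varphi_m=\int\lambda_m(b)\,\omega(n(b))\varphi\,db$, where $\lambda_m$ is uniformly bounded and supported on $|b|\ll p^m$. Translation by $n(b)$ changes $\Phi^\circ$ by a factor at most polynomial in $|b|$. Thus $\|\Phi_{\varphi_m}\|_{9/5}\ll p^{Cm}$ for some $C$. Interpolating the two bounds gives $\|\Phi_{\varphi_m}\|_r\to0$ for $r<2$ close to 2.
\end{proof}

\begin{proposition}\label{test}
There are $f_p\in\sigma_p$ and compact open sets $\Omega_{1,p},\Omega_{2,p}\subset V_p^2$ such that
\begin{itemize}
\item[(i)] $Q(x,y)$ is nonsingular for all $x\in\Omega_{1,p}$ and $y\in\Omega_{2,p}$;
\item[(ii)] $Q(x)$ is nonsingular and $x^\perp$ is anisotropic for all $x\in\Omega_{1,p}\cup\Omega_{2,p}$;
\item[(iii)] $Z_p(f_p,f_p,1_{\Omega_{1,p}},1_{\Omega_{2,p}})\ne0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $U$ be as in (A), and let $T_0$ be a Gram matrix of $U^\perp$. The $T_0$-twisted Jacquet module of $\omega$ along the Siegel radical is $C_c^\infty(\SO(U)\backslash\SO(V_p))$. By (A), it has $\pi_p$ as a quotient. The full lift of $\pi_p$ is $\sigma_p$, so the $T_0$-twisted Jacquet module of $\sigma_p$ is nonzero.

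Let $\mathcal T$ be a compact open neighborhood of $T_0$ in its $\GL_2(\Q_p)$-orbit. Put $e=\int\widehat{1}_{\mathcal T}(b)\,n(b)\,db$. On $\cS(V_p^2)$ this operator is multiplication by $1_{\mathcal T}(Q(x))$. On $\sigma_p$ it is a nonzero orthogonal projection. Choose $f_p=ef_p\ne0$, and take $\varphi$ from Lemma \ref{reg}.

Applying $e$ to both variables of $\varphi$ does not change $Z$. Write the result as a combination of characteristic functions of products contained in its support. One of these products has the required properties.
\end{proof}

\section{The height of an arithmetic theta lift}

Let $S\supset\{2,3\}$ be a finite set of primes outside which $B$ and $\sigma$ are unramified. Use Proposition \ref{test} for $p\in S$, and unramified data elsewhere. This gives a holomorphic $f\in\sigma$ and sets $\Omega_i=\prod\Omega_{i,p}$. For $p\in S$, take $K_p$ to be a small principal congruence subgroup that preserves both $\Omega_{i,p}$. Write $Z_i(T)=Z(T,1_{\Omega_i})$, with $Z_i(T)=\emptyset$ unless $T>0$. We form $\Int_v$ with $\Omega=\Omega_1\times\Omega_2$.

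For $p\in S$ and $x\in\Omega_{i,p}$, the commutant of $x_1,x_2$ and $B$ in $\End(H_p)$ is the even Clifford algebra $D_x$ of $x^\perp$. By (ii), it is a quaternion division algebra. Hence
\begin{equation}\label{alg}
x_1,\ x_2\text{ and }B\text{ generate an algebra isomorphic to }M_2(D_x).
\end{equation}
On the other hand, by (i),
\begin{equation}\label{alg2}
x,\ y\text{ and }B\text{ generate }\End(H_p)=M_8(\Q_p)\qquad(x\in\Omega_{1,p},\ y\in\Omega_{2,p}).
\end{equation}

Let $(A,x)$ be a point of $Z_i(T)$, or of its model over $\Z[1/S]$, with values in a valued field. By \eqref{alg}, $A$ has an action of a non-split central simple $\Q$-algebra of dimension 16. Nonzero modules over this algebra have dimension at least 8. So a semistable reduction of $A$ has no toric part.

Thus $Z_i(T)$ is complete, its model over $\Z[1/S]$ is proper, and all its points have potentially good reduction. Also $Z_1(T_1)$ and $Z_2(T_2)$ are disjoint, since $V$ has no positive definite subspace of dimension 4.

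Say that a finitely supported family $(c_T)_{T>0}$ \emph{represents $f$ at level $\Gamma$} if
\[
\sum_Tc_T\,a_T(F)=\langle F,f\rangle
\]
for every holomorphic form $F=\sum_{T>0}a_T(F)q^T$ of weight $5/2$ and level $\Gamma$. Such families exist, because these forms make up a finite-dimensional space. For small $\Gamma$, the cycle $\sum c_TZ_i(T)$ has class $\Theta(f,1_{\Omega_i})$.

\begin{proposition}\label{local}
Let $(c_T)$ represent $f$ at a sufficiently small level. Then $Z=\sum c_TZ_2(T)$ is admissible. Its flat extensions and its current can be chosen so that, for every nonsingular $T_1$,
\begin{itemize}
\item[(I)] $\langle Z_1(T_1),Z\rangle_p=\sum_{T_2}\bar c_{T_2}\sum_T\Int_p(T)$ for $p\notin S$;
\item[(II)] $\langle Z_1(T_1),Z\rangle_p=0$ for $p\in S$;
\item[(III)] $\langle Z_1(T_1),Z\rangle_\infty=\sum_{T_2}\bar c_{T_2}\sum_T\Int_\infty(T,\mathrm{diag}(v,1))+b(T_1,v)$ for all $v>0$.
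\end{itemize}
Here $T$ runs over the nonsingular matrices with diagonal blocks $T_1,T_2$. The series $\sum b(T_1,v)q^{T_1}$ is a smooth modular form of weight $5/2$ and moderate growth, and it is orthogonal to $f$.
\end{proposition}

The three parts are proved in the next three sections.

\begin{proof}[Proof of Theorem \ref{gz}]
For $p\in S$, the map $Q$ is submersive on $\Omega_p$. So the density $O_p(T)$ of the push-forward of $1_{\Omega_p}$ is a Schwartz function supported on nonsingular $T$. Thus $\Phi_{1_{\Omega_p}}$ has compact support in the big cell. Extend it to a section $\Phi_p(s)$ supported in the big cell, with $\Phi_p(wn(b),s)$ independent of $s$. Use the standard sections at the other places.

Only the big cell contributes to $E(\tau,s)$, so $E_T=\prod_vW_{T,v}$ for all $T$. For $p\in S$, the factor $W_{T,p}(s)$ is a constant multiple of $O_p(T)$, independent of $s$. Hence $E_T=0$ unless $T$ and its two diagonal blocks are nonsingular, and $E(\tau,0)=0$. Theorem \ref{asw} gives
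\begin{equation}\label{der}
\kappa_0E_T'(\tau,0)=\vol(K)\sum_{w\notin S}\Int_w(T)\,q^T .
\end{equation}

Put $\mathcal E(\tau_1,\tau_2,s)=E(\mathrm{diag}(\tau_1,-\bar\tau_2),s)$. By the doubling method (see \cite{Ga}), the complex conjugate of $\langle\mathcal E(\cdot,\tau_2,s),f\rangle$ is a holomorphic form $f_s(\tau_2)$ in $\sigma$, of level independent of $s$, and
\[
\langle f,f_s\rangle=Z_\infty(s)\,\frac{L^S(s+\frac12,\sigma)}{\zeta^S(2s+2)\zeta^S(2s+4)}\prod_{p\in S}Z_p(s).
\]
The local integrals converge near $s=0$. For $p\in S$, $Z_p(0)$ is the nonzero number in Proposition \ref{test}(iii). Also $Z_\infty(0)\ne0$, since it is the integral of the absolute square of a discrete series coefficient. As $E(\tau,0)=0$, we get $L(\frac12,\sigma)=0$.

Let $f^\dagger$ be the derivative of $f_s$ at $0$ along real $s$. Choose $(c_T)$ as in Proposition \ref{local}, at a level at which $f^\dagger$ is modular. Put
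\[
F(\tau_1)=\vol(K)\sum_{T_1>0}h_Z(Z_1(T_1))\,q^{T_1}.
\]
By Proposition \ref{local} and \eqref{der}, this is the Fourier expansion of
\[
\kappa_0\sum_{T_2}\overline{c_{T_2}\,a_{T_2}\big(\overline{\mathcal E'(\tau_1,\cdot,0)}\big)}+\vol(K)\sum_{T_1}b(T_1,v)\,q^{T_1},
\]
where $a_{T_2}$ is the coefficient of $q^{T_2}$ computed on $\mathrm{Im}\,\tau_2=1$. So $F$ is a holomorphic modular form, and
\[
\langle F,f\rangle=\kappa_0\,\overline{\textstyle\sum c_{T_2}a_{T_2}(f^\dagger)}=\kappa_0\langle f,f^\dagger\rangle .
\]

Now let $(c_T')$ represent $f$ at a small level at which $F$ is modular. The cycle $\sum c'_TZ_1(T)$ is admissible, by Proposition \ref{local} with the indices exchanged. Its height against $Z$ is $\sum c_T'a_T(F)=\langle F,f\rangle$. This proves the formula for the data $(f,f,1_{\Omega_1},1_{\Omega_2})$, with $\kappa=\kappa_0Z_\infty(0)$.

By equivariance, $\Theta$ factors through the irreducible module $\pi_f=\otimes\pi_p$, and $\prod Z_p^\natural$ is an invariant Hermitian form on $\pi_f$. The vector given by $(f,1_{\Omega_2})$ is nonzero by (iii), so it generates $\pi_f$. By Lemma \ref{adm}, every $\Theta(f_1,\varphi_1)$ is the class of an admissible combination of Shimura curves, and the height is a second invariant form on $\pi_f$. The two forms are proportional. We have computed the ratio on a pair where $\prod Z_p^\natural\ne0$.
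\end{proof}

\section{Local Heights I}

Let $p\notin S$. Then $\tM$ has a smooth projective model over $W$ with relative boundary divisor \cite{MP}. Let $\xi_i(T)$ be the derived intersection of the two special divisors on the model of $Z_i(T)$, pushed forward to this model. Its support is proper over $W$ and lies in the interior.

A Koszul complex on two elements of a discrete valuation ring, with homology of finite length, has Euler characteristic zero. So $\xi_i(T)\in F^2$, and it is an extension of $Z_i(T)$.

We show in Section \ref{arch} that $Z$ is homologically trivial on $\tM$. By smooth proper base change, the restriction of $\xi=\sum c_T\xi_2(T)$ to the special fiber has $\mathrm{ch}_2=0$ in cohomology. By Riemann--Roch, $\xi$ is flat.

The fiber product of the models of $Z_1(T_1)$ and $Z_2(T_2)$ is the disjoint union, over $T$, of the spaces that define $\Int_p(T)$. Only nonsingular $T$ occur, by Proposition \ref{test}(i) at the prime 2. This proves (I).

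\section{Local Heights II}

Let $p\in S$. We work with Berkovich spaces over $L$. Fix a $K$-stable lattice in $H$, so that $A$ is an abelian scheme with an action of an order of $B$. Let $M^g\subset M_K^{\an}$ be the compact domain of good reduction. A geometric point $z\in M^g(C)$ gives an abelian scheme $A_z$ over $\cO_C$.

\subsection{A supersingular neighborhood}
Let $\Sigma_i\subset M^g$ be the set of $z$ for which some $x\in\Omega_{i,p}$, acting on the rational Tate module, extends to quasi-endomorphisms of $A_z[p^\infty]$. It contains the image of $Z_i(T)^{\an}$ for every $T$.

\begin{lemma}\label{sig}
The sets $\Sigma_1,\Sigma_2$ are compact and disjoint. Their points have supersingular reduction.
\end{lemma}

\begin{proof}
Let $\widehat M^g\to M^g$ be the profinite cover that trivializes the Tate module. Choose $a$ such that $p^a\Omega_{i,p}$ preserves that module. Then $x$ extends if and only if, for every $n$, the map $p^ax$ preserves the Hopf algebra of $A_z[p^n]$.

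For fixed $n$, this condition is locally constant in $x$. Locally in $z$, it says that finitely many analytic functions have absolute value at most 1. So the pairs $(z,x)$ with $x$ extending form a closed subset of the compact space $\widehat M^g\times\Omega_{i,p}$. Its image is $\Sigma_i$.

At a point of $\Sigma_1\cap\Sigma_2$, the algebra $M_8(\Q_p)$ would act on the 4-dimensional space $\mathrm{Lie}\,A_z[1/p]$, by \eqref{alg2}. This is impossible.

By \eqref{alg}, the reduction of $A_z[p^\infty]$ at a point of $\Sigma_i$ is isogenous to the square of a group of height 4 and dimension 2 with $D_x$-action. The \'etale parts of this group and of its dual have height divisible by 4, so they vanish. The only remaining possibility is that all slopes are $\frac12$.
\end{proof}

The supersingular locus of a Siegel moduli space in characteristic $p$ is proper. So the points with supersingular reduction form an open subset of $\tM^{\an}$. Remove $\Sigma_1$ from it to get an open neighborhood $N^+$ of $\Sigma_2$.

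Model functions are dense in the continuous functions \cite{Gu}. Choose one that is positive on $\Sigma_2$ and negative off $N^+$. On a suitable normal projective model $\cX$ of $\tM$, it is given by a difference of two effective vertical $\Q$-divisors with disjoint supports. Let $Y$ be the support of the first. Let $\fU$ be the complement of the second in the $p$-adic completion of $\cX$, and let $N$ be its generic fiber. Then
\begin{equation}\label{nbhd}
Y\subset\fU\text{ is proper},\qquad\Sigma_2\subset\red^{-1}(Y)\subset N\subset N^+ .
\end{equation}

Let $V_{dR}$ be the bundle of special endomorphisms of $H_1^{dR}(A)$, and let $F^0V_{dR}$ be the subbundle that preserves the Hodge filtration. After blowing up $\cX$, we may assume that the line bundle $\cL=V_{dR}/F^0V_{dR}$ extends over $\fU$. We may also assume that $A$ extends, with its action and its level structure $\eta^p$ away from $p$.

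\begin{lemma}
The reduction of $A$ is, \'etale locally on $\fU$, isogenous to a constant abelian scheme.
\end{lemma}

\begin{proof}
Quasi-isogenies lift uniquely over nilpotent thickenings, so we may work on the reduced special fiber. Let $R$ be its henselization at a closed point. The group $A[p^\infty]$ is isoclinic, so over $R$ it is isogenous to a constant group \cite[\S3]{OZ}. The corresponding quotient of $A$ is constant over the completion of $R$, by Serre--Tate theory. Schemes of isomorphisms of abelian schemes are unramified, so it is constant over $R$. Now spread out.
\end{proof}

So the special quasi-endomorphisms of the reduction form a locally constant \'etale sheaf $\cV$ on $\fU$. Its stalk $V'$ is positive definite. Since the fibers are supersingular, $\eta^p$ identifies $V'_\ell$ with $V_\ell$ for all $\ell\ne p$. By the product formula, $V'_p\not\cong V_p$.

\subsection{Tubes around the curves}
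Cover $\fU$ by finitely many connected affine \'etale charts $\fU_j$ as in the lemma. Let $N_j$ be their generic fibers.

A pair $x\in(V'_p)^2$ acts on the Dieudonn\'e crystal over $\fU_j$, and so gives a horizontal section of $V_{dR}^2$ on $N_j$. Let $s(x)\in\Gamma(N_j,\cL^{\oplus2})$ be its image. It is linear in $x$. By Grothendieck--Messing theory, $s(x)$ vanishes at $z$ exactly when $x$ lifts to $A_z[p^\infty]$. Put
\[
E_j=\{(x,z):s(x)(z)=0\}\subset(V_p')^2\times N_j .
\]
For a $K_p$-stable compact open set $\Delta\subset V_p^2$, let $E_j(\Delta)$ be the subset where the lift acts on the Tate module by an element of $\Delta$.

\begin{lemma}\label{open}
The set $E_j(\Delta)$ is compact, and it is open in $E_j$.
\end{lemma}

\begin{proof}
On $E_j(\Delta)$ a fixed power of $p$ makes the lift integral, hence also its reduction. The isogeny to a constant scheme on $\fU_j$ is fixed, so $x$ stays in a fixed lattice.

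Choose $a$ so that $p^ax$ is integral modulo $p$ for $x$ in this lattice, and $p^a\Delta$ preserves the Tate module. An element $y\in\Delta$ is a lift of $x$ at $z$ exactly when, for every $n$, the map $p^ay$ extends to $A_z[p^n]$ and agrees with $p^ax$ modulo $p$. As in Lemma \ref{sig}, these conditions are closed. So $E_j(\Delta)$ is the image of a compact set.

Conversely, let $x$ range over a compact set. Then a fixed multiple of $x$ is integral modulo $p^2$, so its lift is integral by Grothendieck--Messing theory. Over this compact set, $E_j$ is therefore covered by the disjoint compact sets $E_j(\Delta)$ and $E_j(\Delta'\setminus\Delta)$, for $\Delta'$ large. This gives openness.
\end{proof}

\begin{lemma}\label{tube}
There are an integer $k$ and, for each $j$ and $x\in(V_p')^2$, a union $N_j(x)$ of connected components of $\{z\in N_j:\|s(x)(z)\|\le|p|^k\}$, with the following properties.
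\begin{itemize}
\item[(i)] A zero $z$ of $s(x)$ lies in $N_j(x)$ if and only if $(x,z)\in E_j(\Omega_{2,p})$.
\item[(ii)] The set $N_j(x)$ reduces into $Y$.
\item[(iii)] The sets $N_j(x)$ agree on the overlaps of the charts.
\item[(iv)] The set $N_j(x)$ is empty for $x$ outside a compact set $\mathcal C_j$. It depends only on $x$ modulo a lattice on which $\|s\|\le|p|^{k+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal C_j$ be a lattice containing the projection of $E_j(\Omega_{2,p})$. The compact sets
\[
E_{j,k}=\{(x,z)\in\mathcal C_j\times N_j:\|s(x)(z)\|\le|p|^k\}
\]
decrease to $E_j\cap(\mathcal C_j\times N_j)$. By Lemma \ref{open}, we can separate $E_j(\Omega_{2,p})$ from the rest of this intersection by two disjoint open sets. The set $\red^{-1}(Y)$ is open and contains $\Sigma_2$, so we may take the first open set to lie over it.

For large $k$, these open sets split $E_{j,k}$ into two compact pieces. Let $N_j(x)$ be the fiber of the first piece. This gives (i) and (ii).

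On an overlap, the symmetric differences of the two first pieces form a decreasing sequence of compact sets with empty intersection. So they are empty for large $k$, which gives (iii).

Fix such a $k$. Then $E_{j,k}$ is stable under a small lattice. Its two disjoint compact pieces are stable under a smaller one. This gives (iv).
\end{proof}

\subsection{The extension}
For $x\in\mathcal C_j$, let $I_j(x)$ be the fractional ideal on $\fU_j$ generated by $p^k$ and the two coordinates of $s(x)$. There are only finitely many such ideals. By flattening \cite{BL}, an admissible blow-up of $\fU_j$ is dominated by the pull-back of one of $\cX$. So we can make all these ideals invertible.

Take a regular alteration $\rho:\cY\to\cX$ of the resulting model \cite{dJ}. It does not depend on $T$ or on $(c_T)$. Let $\fV_j$ be the pull-back of $\fU_j$ to the completion of $\cY$.

The open subset of $\fV_j$ where $p^k$ generates $I_j(x)$ has generic fiber $\{\|s(x)\|\le|p|^k\}$. By normality, its connected components correspond to those of its generic fiber. So $N_j(x)$ determines an open formal subscheme $\fV_j(x)$, on which $p^{-k}s(x)$ is a section of $\cL^{\oplus2}$. Let $\mathcal K(x)$ be the Koszul complex of this section.

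Its zero scheme is closed in $\fV_j$. Indeed, it is an open and closed part of the zero scheme of $s(x)$, viewed as a section of $(I_j(x)\cL)^{\oplus2}$. By Lemma \ref{tube}(ii), it lies over $Y$. So the homology sheaves of $\mathcal K(x)$ extend by zero to coherent sheaves on $\fV_j$. For $T>0$ put
\[
\mathcal H_i(T)=\bigoplus_{x\in(V')^2,\ Q(x)=T,\ \eta^p(x)\in\Omega_2^p}H_i(\mathcal K(x)).
\]
This sum is finite, since $V'$ is definite. By Lemma \ref{tube}(iii), these sheaves descend from the charts. Their support lies over the proper set $Y$, so they extend by zero to the completion of $\cY$. By Grothendieck's existence theorem they are algebraic. Put $\xi(T)=\sum(-1)^i[\mathcal H_i(T)]$.

By Serre--Tate theory and Lemma \ref{tube}(i), the restriction of $Z_2(T)$ to $N_j$ is the disjoint union of the zero schemes of $s(x)$ in $N_j(x)$, for the $x$ in this sum. These zero schemes are smooth of codimension 2, by the Kodaira--Spencer isomorphism. Also, all of $Z_2(T)$ lies over $N$. Hence the generic fiber of $\mathcal H_i(T)$ is $L_i\rho^*\cO_{Z_2(T)}$.

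As in the previous section, $\xi(T)\in F^2$. So $\xi(T)$ is an extension of $Z_2(T)$.

\begin{lemma}\label{key}
For each coherent sheaf $\cF$ on the special fiber of $\cY$, the series $\sum_{T>0}\chi(\xi(T)\cdot\cF)\,q^T$ is a combination of holomorphic theta series of $V'$. Its level is bounded independently of $\cF$.
\end{lemma}

\begin{proof}
On a connected normal variety, a locally constant \'etale sheaf of finite-dimensional $\Q$-vector spaces has finite monodromy. So each component of the special fiber has a finite normal connected cover $Y'$ such that $\cV$ is constant on the part of $Y'$ over $\fU$. Rationally, the class of $\cF$ is a combination of direct images from these finitely many covers. We may therefore assume that $\cF$ is a sheaf on one $Y'$.

Over $Y'$, each $x\in(V_p')^2$ is a global section of $\cV^2\otimes\Q_p$. So it defines a complex $\mathcal K(x)\otimes\cF$ on an open subset of $Y'$, whose homology has proper support. Let $m(x)$ be its Euler characteristic. The Tor spectral sequence gives
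\[
\chi(\xi(T)\cdot\cF)=\sum_{x\in(V')^2,\ Q(x)=T}1_{\Omega_2^p}(\eta^px)\,m(x).
\]

The sheaf $\cF$ is killed by $p$. So the complex depends only on the sets $N_j(x)$ and on $p^{-k}s(x)$ modulo $p$. By Lemma \ref{tube}(iv), $m$ is supported in a fixed compact set and is invariant under a fixed lattice.

Thus the series is the theta series of the Schwartz function $1_{\Omega_2^p}\otimes m$, and this function lies in a fixed finite-dimensional space. The theta series has no singular terms, by Proposition \ref{test}(ii) at another prime of $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}(II)]
Since $V'_p\not\cong V_p$, the series in Lemma \ref{key} are orthogonal to $f$ by (O). Let $(c_T)$ represent $f$ at a level at which they are all modular. Then $\xi=\sum c_T\xi(T)$ satisfies $\chi(\xi\cdot\cF)=0$ for every $\cF$. So it is a flat extension of $Z$.

The special fiber of its support lies over $\fU$. By \eqref{nbhd}, neither $Z_1(T_1)$ nor the boundary meets $N$. So the closures of their preimages miss the support of $\xi$. This gives condition (b) of admissibility at $p$, and it gives $\langle Z_1(T_1),Z\rangle_p=0$.
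\end{proof}

\section{Local Heights III}\label{arch}

For nonsingular $T$ of size 2 put
\[
\kk_i(T,v)=\sum_{x\in V^2,\ Q(x)=T}1_{\Omega_i}(h^{-1}x)\,\kk(xv^{1/2}),
\]
and define $\gr_i(T,v)$ in the same way. The series $\theta_i(\tau)=\sum_T\kk_i(T,v)q^T$ is the Kudla--Millson theta function of $V$, of weight $5/2$. By (O), $\langle\theta_i,f\rangle=0$ at every point of $M_K(\C)$.

\begin{lemma}\label{decay}
The forms $\kk_i(T,v)$, $\gr_i(T,v)$ and their derivatives are rapidly decreasing on $M_K(\C)$, also when the sums are taken in absolute value. For each $n$ there is $n'$ such that $|\theta_i(\tau)(z)|\ll\|\tau\|^{n'}\|z\|^{-n}$ on Siegel sets.
\end{lemma}

\begin{proof}
On a Siegel set in $\D$, let $t$ be the largest torus coordinate. There is a rational isotropic vector $e$ with $|e|_z\asymp t^{-1}$.

Every $x$ in our sums has $x^\perp$ anisotropic. So one of the numbers $(x_1,e)$, $(x_2,e)$ is a nonzero element of a fixed lattice in $\Q$. Hence $|x|_z\gg t$.

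The number of lattice points with $|x|_z\le r$ is polynomial in $r$ and $t$. The lemma now follows from the Gaussian bounds in Section \ref{green}(ii).
\end{proof}

Let $\alpha$ be a smooth $(1,1)$-form such that $\alpha$ and $dd^c\alpha$ have moderate growth. By Lemma \ref{decay}, Stokes' theorem has no boundary term, and
\begin{equation}\label{stokes}
\int_{Z_i(T)}\alpha=\int\kk_i(T,v)\wedge\alpha-\int\gr_i(T,v)\wedge dd^c\alpha .
\end{equation}

Suppose that $dd^c\alpha=0$. Then $\sum_Tq^T\int_{Z_2(T)}\alpha=\int\theta_2\wedge\alpha$ is a holomorphic modular form, of level independent of $\alpha$, and it is orthogonal to $f$. So $\int_Z\alpha=0$. This is condition (a). In particular $Z$ is homologically trivial on $\tM$. With the two previous sections, this shows that $Z$ is admissible.

\begin{proof}[Proof of Proposition \ref{local}(III)]
Put $g_2=\sum c_T\gr_2(T,1)$ and $k_2=\sum c_T\kk_2(T,1)$. Let $\beta$ be a smooth function of compact support on $M_K(\C)$ that equals 1 near $|Z|$.

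Then $\beta g_2$ is a Green current for $Z$ on $\tM$. Its curvature is smooth and exact. By the $\partial\bar\partial$-lemma, the curvature is $-dd^c\alpha'$ for a smooth form $\alpha'$ on $\tM$. Take
\[
g=\beta g_2+\alpha'=g_2+\alpha,\qquad\alpha=\alpha'-(1-\beta)g_2 .
\]
Then $dd^cg+\delta_Z=0$. The form $\alpha$ is smooth of moderate growth, and $dd^c\alpha=-k_2$. By \eqref{stokes},
\[
\int_{Z_1(T_1)}\bar g=\Big(\int_{Z_1(T_1)}\bar g_2+\int\gr_1(T_1,v)\wedge\bar k_2\Big)+\int\kk_1(T_1,v)\wedge\bar\alpha .
\]

By Lemma \ref{decay}, we may unfold the term in parentheses into a sum over orbits of pairs $(x,y)$. Each pair has nonsingular Gram matrix. By Section \ref{green}(iii), this term equals
\[
2\sum_{T_2}\bar c_{T_2}\sum_T\Int_\infty(T,\mathrm{diag}(v,1)).
\]
So (III) holds with $\sum b(T_1,v)q^{T_1}=\frac12\int\theta_1\wedge\bar\alpha$. By Lemma \ref{decay}, this function has moderate growth, and Fubini's theorem applies to its Petersson product with $f$. That product vanishes because $\langle\theta_1,f\rangle=0$.
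\end{proof}

\end{document}
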